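\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Sp}{\mathbb S}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
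\newcommand{\PP}{\mathsf P}\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Sim}{Sim}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Prescribed shape dynamics]{Prescribed shape dynamics for the energy-critical wave equation in dimensions three, four and five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the focusing energy-critical wave equation in dimensions three, four and five, we show that fixed-profile soliton resolution fails in the conformal class of every sign-changing stationary state. It fails both for global solutions and for type~II blow-up, and the scale may follow any power law other than the self-similar one. No nondegeneracy is assumed. In dimension three, the limit sets of precompact core trajectories are exactly the nonempty compact connected sets of stationary states. The same classification holds within the five-dimensional conformal class used by Chen, Holmer and Shen. In an arbitrary conformal class in dimensions four and five, we realize every compact connected set of states with nonzero monopole. The proof steers the core with waves that vanish inside a light cone.
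\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We prescribe the asymptotic shape of a soliton of the focusing energy-critical wave equation
\begin{equation}\label{nlw}
 \Box u=f(u),\qquad \Box=\partial_t^2-\Delta,\qquad f(u)=|u|^{p-1}u,\qquad p=\frac{N+2}{N-2},
\end{equation}
in dimension $N\in\{3,4,5\}$. Let $\cH=\dot H^1\times L^2$ and $\vec u=(u,u_t)$. A solution on $I$ is a real distributional solution with $\vec u\in C(I;\cH)$ and $u\in L^p_{\rm loc}(I;L^{2p})$. By \cite[Lemma~2.5]{DKM16}, this is the usual notion.

Let $\Sigma$ be the set of nonzero $\dot H^1$ solutions of $-\Delta Q=f(Q)$. We put
\[
 Q_\lambda=\lambda^{1-\frac N2}Q(\cdot/\lambda),\qquad L_Q=-\Delta-f'(Q),
\]
and take $\ker L_Q$ in $\dot H^1$. Stereographic projection identifies the elements of $\Sigma$ with $C^4$ functions on $\Sp^N$ \cite[Proposition~3.1]{DKM16}, and the conformal group $G$ of the sphere acts on $\Sigma$. The subgroup fixing the pole $\infty$ is the group $\Sim$ of Euclidean similarities. We call a $\Sim$-orbit in $\Sigma$ a \emph{shape}.

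The fixed-profile resolution conjecture \cite[Conjecture~5.5]{DKM15} predicts that a bounded solution splits into a free wave and finitely many traveling waves, with shapes independent of the sequence of times. Chen, Holmer and Shen \cite[Theorem~1.1]{CHS5} disproved it for $N=5$. They select one state $Q_*$, prove that it is nondegenerate, and construct a global solution whose core alternates between $Q_*$ and a nearby shape in $GQ_*$. We ask which states admit such motion, which sets of limits occur, and whether the motion can take place in finite time.

We fix $\nu\in\R\setminus\{1\}$ and set $\lambda(t)=|t|^\nu$. If $\nu<1$, we take $t>0$ and $T_+=\infty$. If $\nu>1$, we take $t<0$ and $T_+=0$. A curve $Q(t)\in\Sigma$, defined for $t$ near $T_+$, is \emph{realized} if for every $\eps>0$ there are a solution $u$ on some interval $[t_*,T_+)$ and a finite-energy free wave $v_L$ such that
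\begin{gather}
 \sup_{t_*\le t<T_+}\|\vec u(t)-(Q(t)_{\lambda(t)},0)\|_\cH\le\eps,\label{close}\\
 \|\vec u(t)-(Q(t)_{\lambda(t)},0)-\vec v_L(t)\|_\cH\longrightarrow0\qquad(t\to T_+).\label{decomp}
\end{gather}
For $\nu>1$, such a solution has type~II blow-up at time zero. The \emph{limit set} of the curve consists of the $\dot H^1$ limits of $Q(t_n)$ along sequences $t_n\to T_+$.

\begin{theorem}[Main Theorem]\label{main}
Let $\nu\ne1$, and let $\cC\subset\Sigma$ be nonempty, compact and connected in $\dot H^1$. Assume one of the following.
\begin{enumerate}[label=\rm(\roman*)]
\item $N=3$.
\item $N\in\{4,5\}$, the set $\cC$ lies in one conformal class, and each $Q\in\cC$ has nonzero monopole $\lim_{|x|\to\infty}|x|^{N-2}Q(x)$.
\item $N=5$ and $\cC\subset GQ_*$, where $Q_*$ is the state of \cite{CHS5}.
\end{enumerate}
Then $\cC$ is the limit set of a realized $C^2$ curve with precompact image.
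\end{theorem}

The limit set of a continuous precompact curve is always nonempty, compact and connected. Thus (i) and (iii) are complete classifications. Case (iii) with $\nu=0$ contains the counterexample of \cite{CHS5}. The condition in (ii) holds on an open dense subset of every conformal class, and this gives the following consequence.

\begin{corollary}[Every sign-changing state]\label{every}
Let $N\in\{3,4,5\}$, $\nu\ne1$ and $\eps>0$, and let $Q\in\Sigma$ change sign. There is a solution with
\[
 \sup_{t_*\le t<T_+}\|\vec u(t)-(Q_{\lambda(t)},0)\|_\cH\le\eps
\]
which satisfies \eqref{decomp} and whose limit set meets uncountably many shapes in $GQ$. It has no fixed-profile resolution, even if countably many profiles are allowed.
\end{corollary}

The sign condition is necessary. By \cite{CGS}, a state of one sign is a ground state, and its conformal class is a single shape.

We also prescribe the whole trajectory. Let $F\ne0$ belong to $\Sigma$ or to $\ker L_Q$. Its Kelvin transform $F^*=|x|^{2-N}F(x/|x|^2)$ satisfies $|\Delta F^*|\lesssim|F^*|$. By unique continuation and the local expansion of such functions \cite{CF}, there is a nonzero homogeneous harmonic polynomial $H$, of some degree $n$, such that
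\begin{equation}\label{tail}
 F(x)=H(x)|x|^{2-N-2n}+o(|x|^{2-N-n})\qquad(|x|\to\infty).
\end{equation}
The expansion can be differentiated once. We write $\ord F=n$ and $\ord0=\infty$, and set
\[
 l=1\quad\text{if }N=3,\qquad l=0\quad\text{if }N=4,5.
\]
We call $Q$ \emph{admissible} if there is no nonzero $K\in\ker L_Q$ with $\ord K>l$ such that $f''(Q)K$ has nonnegative integral over every line. Every state with $\ord Q\le l$ is admissible (Proposition~\ref{geometry}). A \emph{regular curve} is a map $\gamma:[0,\infty)\to\Sigma$ which is of class $C^2$, with precompact image, in the space $C^2(\Sp^N)$.

\begin{theorem}[Prescribed trajectories]\label{paths}
Let $N\in\{3,4,5\}$ and $\nu\ne1$, and let $\gamma$ be a regular curve.
\begin{enumerate}[label=\rm(\alph*)]
\item If $\gamma'$ and $\gamma''$ are bounded and every limit point of $\gamma$ at infinity is admissible, then $Q(t)=\gamma(|\log_2|t||)$ is realized.
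\item If every $\gamma(s)$ is admissible, then $Q(t)=\gamma(\vartheta(|\log_2|t||))$ is realized for some smooth nondecreasing $\vartheta$ tending to infinity.
\end{enumerate}
\end{theorem}

\begin{remark}[What remains open]
For $N=4,5$ we do not know whether every state with zero monopole is admissible. This is the reason for the monopole condition in (ii). Our solutions are driven by incoming radiation, and we make no claim for smooth compactly supported data. The curve in Theorem~\ref{paths} need not stay in one conformal class, but we know of no curve in $\Sigma$ that leaves its class. We therefore do not decide the conjecture of resolution by conformal classes \cite[Conjecture~1.3]{CHS5}.
\end{remark}

\subsection{Related results and the role of nondegeneracy}
Duyckaerts, Jia, Kenig and Merle \cite{DJKM} proved resolution along a sequence of times for $N=3,4,5$. Besides \cite{CHS5}, Chen, Holmer and Shen gave global counterexamples for two particular states in dimension three \cite{CHS3,CHSH}. Each construction relies on a computation of the kernel. In \cite[Proposition~2.6]{CHSC}, again for $N=3$ and global solutions, they realize a short piece of any analytic arc that is transverse to the conformal classes and has constant kernel dimension, after a conformal normalization. In Theorem~\ref{paths} the curve may be long, and the kernel may contain nonintegrable directions and change dimension.

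For $N=3$, \cite[Corollary~1.7]{CHSC} gives a threshold $B_0$ for the rest mass per velocity, below which fixed-profile resolution holds and above which it fails. The proof there shows that $B_0$ is at least the infimum of the energies of sign-changing states. By Corollary~\ref{every}, $B_0$ equals this infimum.

For the ground state with $N=3$, all rates $\nu>1$ were obtained in \cite{KST,KS}, and global solutions with $|\nu|$ small in \cite{DK}; see also \cite{Pillai}. Samuelian \cite{Sam} obtained $\nu>2$ for $N=4$ and $\nu>4$ for $N=5$. Those solutions are radial. Theorem~\ref{paths} gives every $\nu\ne1$, without radial symmetry. Blow-up with fixed sign-changing profiles appears in \cite{CHSH}. Nonunique bubbles are known for the harmonic map flow \cite{Top} and for wave maps \cite{EM} with special targets. To our knowledge, Corollary~\ref{every} gives the first finite-time singularities of \eqref{nlw} with a nonunique shape, and the first counterexample of either kind for $N=4$.

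We take from \cite{CHS5} the idea that a high-frequency packet exerts a quadratic impulse given by a line integral of $f''(Q)K$, and that these impulses should span positively. Driving the scale linearly by radiation goes back to works such as \cite{Jen,Pillai}. Our Green operator uses the plane-wave representation of Lax and Phillips \cite{LP}. We identify the obstructions to solvability by the compactness--uniqueness argument of Bardos, Lebeau and Rauch \cite{BLR}. As in \cite{DKM16}, Meshkov's theorem shows that growing modes radiate.

\subsection{Outline of the proofs}
There are four steps.
\begin{enumerate}[label=(\arabic*),leftmargin=*,itemsep=.5ex]
\item \textbf{Waves outside a cone.} A source supported in $\{|t|\le|x|+1\}$ has a linearized response with the same support, provided it is orthogonal to finitely many zero modes (Section~\ref{sec:linear}). Negative eigenvalues give no obstruction, and no decay estimate for $L_Q$ is needed.
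\item \textbf{Control of the zero modes.} A free wave with a step profile acts linearly on the slowly decaying zero modes. Quadratic impulses act on the others with both signs (Sections~\ref{sec:geometry} and~\ref{sec:control}).
\item \textbf{Superposition.} We place many cones along the time axis and share each error among the cones whose exteriors contain it. One contraction then gives an exact solution (Section~\ref{sec:glue}).
\item \textbf{Limit sets.} We choose a curve with the required limit set (Section~\ref{sec:geometry}) and exclude fixed profiles by a weak limit at the core (Section~\ref{sec:obstruction}).
\end{enumerate}

\section{Main propositions and proof of Theorem~\ref*{main}}

We write $S=L^p_tL^{2p}_x$, $S_0(t)=\sin(t|D|)/|D|$ and $\cR F(t)=\int_{-\infty}^tS_0(t-s)F(s)\,ds$. For $\vec w\in C(\R;\cH)$, we set
\[
 \|w\|_\cX=\sup_t\|\vec w(t)\|_\cH+\|w\|_S,\qquad
 \|w\|_\cZ=\|w\|_\cX+\|\Box w\|_{L^1L^2}.
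\]
The Strichartz estimate gives $\|w\|_\cZ\lesssim\|\vec w(0)\|_\cH+\|\Box w\|_{L^1L^2}$. Let
\[
 \Omega_R=\{|t|\le|x|+R\},\qquad \|F\|_\cY=\|\jp x^{1/4}F\|_{L^1L^2}.
\]
We denote by $\cZ_R$ and $\cY_R$ the functions supported in $\Omega_R$ with finite $\cZ$ and $\cY$ norms. We abbreviate $\Omega=\Omega_1$ and $\cY=\cY_1$.

Let $\sigma=\frac12$ if $N=4$, and $\sigma=0$ otherwise. For a profile $\rho$ on $\R\times\Sp^{N-1}$, we define
\[
 \PP\rho(t,x)=\int_{\Sp^{N-1}}(\partial_s^{1-l}\rho)(t+\theta\cdot x,\theta)\,d\theta .
\]
Sobolev norms of profiles are taken in $s$, with values in $L^2(\Sp^{N-1})$. By Plancherel in polar coordinates, $\PP$ is a multiple of an isometry from $\dot H^\sigma$ onto the finite-energy free waves. The value of $\PP\rho$ at $(t,x)$ involves only $s\in[t-|x|,t+|x|]$.

We use two kinds of control waves. A \emph{packet} is a function $v=\cR\Box v+\PP\rho\in\cZ_1$ for which
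\[
 \|v\|_\cP=\|v\|_\cZ+\sup_t\jp t^2\|\jp x\Box v(t)\|_2+\|\jp s\rho\|_{H^\sigma}<\infty.
\]
Next, fix a smooth odd function $\Phi$ with $\Phi=1$ on $[1,\infty)$, and let $\cB$ be the space of homogeneous harmonic polynomials of degree $l$. For $b\in\cB$ we set
\[
 h_b=\PP[\Phi(s)b(\theta)].
\]
This is a bounded free wave, of infinite energy if $b\ne0$. It is even in $t$. It is supported in $\Omega$, because $\PP$ annihilates the profile $b(\theta)$. Cutting off $\Phi$ outside $|s|\le R$, we find
\begin{equation}\label{hlocal}
 \|h_b\|_{S(|t|+|x|\le R)}\lesssim R^{1/2}|b|\qquad(R\ge1).
\end{equation}

Fix $A\ge1$. For $\Lambda\ge1$, we call $Q$ \emph{$\Lambda$-controllable} if the following holds for every measurable $q$ on $\Omega$ with
\begin{equation}\label{qclass}
 |q|\le A\jp x^{2-N},\qquad |q-Q|\le\Lambda^{-1}.
\end{equation}
There is a map $F\mapsto(v,b,w)\in\cP\times\cB\times\cZ_1$ on the ball of radius $\Lambda^{-1}$ in $\cY$, bounded by $\Lambda$ and $\Lambda$-Lipschitz, such that
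\begin{equation}\label{onecone}
 (\Box-f'(q))v=0,\qquad (\Box-f'(q))(h_b+w)=\tfrac12f''(q)v^2+F.
\end{equation}
This property persists when $\Lambda$ increases. We prove the next three propositions in Sections~\ref{sec:geometry}, \ref{sec:control} and~\ref{sec:glue}.

\begin{proposition}[Stationary geometry]\label{geometry}
\leavevmode
\begin{enumerate}[label=\rm(\alph*)]
\item Every $Q\in\Sigma$ with $\ord Q\le l$ is admissible.
\item Every element of $GQ_*$ is admissible.
\item Each set $\cC$ in Theorem~\ref{main} is the limit set of a regular curve. For $N=3$, all values of the curve can be taken admissible.
\end{enumerate}
\end{proposition}

\begin{proposition}[Control on one cone]\label{control}
For every $A$, each admissible state is $\Lambda$-controllable for some $\Lambda$.
\end{proposition}

\begin{proposition}[Superposition]\label{glue}
Let $\gamma$ be a regular curve with $\gamma',\gamma''$ bounded, and let $A$ be large in terms of $\nu$ and $\sup_s\|\gamma(s)\|_{C^2(\Sp^N)}$. If $\gamma(s)$ is $(\log s)$-controllable for all large $s$, then $\gamma(|\log_2|t||)$ is realized.
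\end{proposition}

\begin{proof}[Proof of Theorems~\ref{paths} and~\ref{main}]
If $Q$ is $\Lambda$-controllable and $\|Q'-Q\|_\infty\le(2\Lambda)^{-1}$, then $Q'$ is $2\Lambda$-controllable. By Proposition~\ref{control}, one value of $\Lambda$ therefore serves on a neighborhood of any compact set of admissible states. Applying this to the limit set of $\gamma$, we obtain Theorem~\ref{paths}(a) from Proposition~\ref{glue}.

For (b), we apply it to each $\gamma([0,j])$. We let $\vartheta$ cross $[j-1,j]$ so late and so slowly that $\gamma\circ\vartheta$ satisfies the hypotheses of Proposition~\ref{glue}.

For Theorem~\ref{main}, we take the curve of Proposition~\ref{geometry}(c). In case (i) we use Theorem~\ref{paths}(b). In cases (ii) and (iii), the elements of $\cC$ are admissible by Proposition~\ref{geometry}(a),(b). We slow the curve down until its first two derivatives are bounded, and use Theorem~\ref{paths}(a).
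\end{proof}

\section{Admissible states and stationary curves}\label{sec:geometry}

We prove the three parts of Proposition~\ref{geometry} in order.

\subsection{Lines near infinity}
Let $m=\ord Q\le l<n=\ord K<\infty$, and suppose that $f''(Q)K$ has nonnegative line integrals. Let $H,H'$ be the polynomials in \eqref{tail} for $Q,K$. After a rotation, $H=cx_N^m$. We dilate a line to infinity and use dominated convergence. It follows that
\[
 f''(H)H'|x|^{-\beta},\qquad \beta=4+2n+2m(p-2),
\]
has nonnegative integral over every line that misses the origin. On the hyperplanes $\Pi_\pm=\{x_N=\pm1\}$, the function $f''(H)$ is a positive multiple of $H$. Hence $g=HH'|x|^{-\beta}$ has nonnegative integral over every line in $\Pi_\pm$.

We put $\kappa=\beta-m-n-N=4-N+n+m(2p-5)$. This is nonnegative, since $n\ge1$, $N\le5$, and $m=1$ only if $p=5$. Spherical harmonics of different degrees are orthogonal. By central projection and the identity $|x|^\kappa=c_\kappa\int_{\Sp^{N-1}}|\theta\cdot x|^\kappa d\theta$, we obtain
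\[
 0=\int_{\Sp^{N-1}}HH'=\sum_\pm\int_{\Pi_\pm}g|x|^\kappa
  =c_\kappa\sum_\pm\int_{\Sp^{N-1}}\Big(\int_{\Pi_\pm}g\,|\theta\cdot x|^\kappa\Big)d\theta .
\]
The integrals converge absolutely, because $|g||x|^\kappa\lesssim|x|^{-N}$. The inner integral is continuous in $\theta$. It is nonnegative, as we see by foliating $\Pi_\pm$ with parallel lines orthogonal to $\theta$. It therefore vanishes for all $\theta$, and $\theta=e_N$ gives $\int_{\Pi_\pm}g=0$.

All line integrals of $g$ in $\Pi_\pm$ must then vanish. So does the Fourier transform of $g|_{\Pi_\pm}$, and $H'=0$. This contradiction proves (a).

\subsection{The class of $Q_*$}
We use two facts from \cite[Section~3.1 and Lemma~3.1]{CHS5}. The kernel of $L_{Q_*}$ is the tangent space to $GQ_*$. The zero set of $Q_*$ on $\Sp^5$ is a regular level set, and it is one orbit of a conjugate of $SO(3)\times SO(3)$ that fixes $Q_*$. Both facts pass to every $Q\in GQ_*$.

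By (a), we may assume that $Q$ vanishes at the pole. Let $K\in\ker L_Q$ have $\ord K>0$, and let $Z$ be a conformal vector field generating $K$. Since $K$ vanishes at the pole, $Z(\infty)$ is tangent to the zero set. Subtracting a generator of the stabilizer of $Q$, we arrange $Z(\infty)=0$. Then $Z$ generates similarities.

We finish with the Newton potential argument of \cite[Section~3.2]{CHS5}. The maximum of $|x|^{2-N}*f'(Q)$ is invariant under $\Sim$ and is attained at some $x_0$. Differentiating along the flow of $Z$, we find $(|x|^{2-N}*g)(x_0)=0$ for $g=f''(Q)K$. Now
\[
 |x|^{2-N}*g=c\,|x|^{1-N}*(|x|^{1-N}*g),\qquad c>0,
\]
and $(|x|^{1-N}*g)(y)$ is a positive multiple of the average of the integrals of $g$ over the lines through $y$. If these are all nonnegative, we conclude that $|x|^{1-N}*g\equiv0$. Hence $|x|^{2-N}*g\equiv0$, so $g=0$ and $K=0$. This proves (b).

\subsection{Curves with a given limit set}\label{sec:curves}
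Let $\mathcal M$ be the conformal class containing $\cC$ if $N=4,5$, and let $\mathcal M=\Sigma$ if $N=3$. We claim that any point of $\mathcal M$ sufficiently close in $\dot H^1$ to $Q\in\mathcal M$ is joined to $Q$ by a piecewise $C^2$ path in $\mathcal M$ of arbitrarily small diameter in $C^2(\Sp^N)$.

For a conformal class, recall that $g_nQ\rightharpoonup0$ when $g_n$ leaves every compact subset of $G$. Points of $GQ$ near $Q$ thus have the form $gQ$ with $g$ near the identity, and the claim follows from $Q\in C^4(\Sp^N)$.

For $N=3$, we follow \cite[Section~3.1]{CHSC}. The equation is analytic and its linearization is Fredholm. Lyapunov--Schmidt reduction writes $\Sigma$ near $Q$ as an analytic graph over a real-analytic subset of $\ker L_Q$. The graph is the same in $H^1(\Sp^3)$ and in every $H^k(\Sp^3)$. The part of the analytic set in a small closed ball is the analytic image of a compact analytic manifold \cite[Theorem~0.1]{BM}. The components of this manifold whose images contain $Q$ cover a neighborhood of $Q$, which proves the claim.

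Since $\cC$ is compact and connected, for each $j$ there is a loop in $\mathcal M$, based at a fixed point of $\cC$, within Hausdorff distance $1/j$ of $\cC$ in $C^2(\Sp^N)$. We concatenate these loops, stopping to second order at each corner. This gives a regular curve $\gamma_0$ with limit set $\cC$.

For $N=3$ it remains to avoid the states of order at least two. Let $F(s,x)=\gamma_0(s)^*(x)$, and let $Z=\{F=|\nabla_xF|=0\}$. All $x$-derivatives of $F$ are $C^1$ in $(s,x)$. At a point of $Z$, the leading Taylor polynomial of $F(s,\cdot)$ is harmonic, of some degree $n\ge2$. One of its derivatives of order $n-2$ is a nonzero trace-free quadratic form, so it has rank at least two. Thus two $x$-derivatives of $F$ of order $n-1$ vanish at that point and have independent gradients, as in \cite{CF}.

It follows that $Z$ lies in a countable union of $C^1$ surfaces, and its image under $(s,x)\mapsto e^sx$ is a null set in $\R^3$. We choose $y$ outside this image and define $\gamma(s)^*=F(s,\cdot+e^{-s}y)$. Then $\gamma$ is regular, has limit set $\cC$, and satisfies $\ord\gamma(s)\le1$. Together with (a), this proves (c).

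\section{Linear estimates outside a light cone}\label{sec:linear}

Throughout this section, $\frac12\le R\le1$ and $\eta=\frac1{100}$. Integration in the radial variable gives the trace inequality
\begin{equation}\label{trace}
 \int_{|x|=r}|\varphi|^2\le2\|\varphi\|_2\|\nabla\varphi\|_2 .
\end{equation}
We have $\jp x^{-\beta}\in L^a_tL^{2a}_x(\Omega)$ whenever $\beta>\frac{N+2}{2a}$. For $w,w'$ supported in $\Omega$, H\"older's inequality therefore gives
\begin{equation}\label{holder}
 \|\jp x^{-4}w\|_\cY\lesssim\min(\|w\|_S,\|w\|_\infty),\qquad
 \|\jp x^{N-6}ww'\|_\cY\lesssim\|w\|_S\|w'\|_S .
\end{equation}
If we restrict the left sides to $|x|>r$, the constants tend to zero as $r\to\infty$. The weights $\jp x^{-4}$ and $\jp x^{N-6}$ bound $f'(Q)$ and $f''(Q)$, up to constants.

\subsection{The free Green operator}
For $F\in L^1L^2$, we define $\rho_F$ by $\PP\rho_F=\int_\R S_0(t-s)F(s)\,ds$. In polar coordinates, its Fourier transform in $s$ is
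\begin{equation}\label{profile}
 \widehat\rho_F(\omega,\theta)=\mathfrak m(\omega)\widetilde F(\omega,\omega\theta).
\end{equation}
Here $\widetilde F$ is the spacetime Fourier transform, and $\mathfrak m$ is positively homogeneous of degree $N-3+l=\frac{N-1}2-\sigma\ge1$. We fix a smooth $\chi$ with $\chi=0$ for $s\le-R$ and $\chi=1$ for $s\ge R$, and set
\[
 \cG F=\cR F-\PP[\chi\rho_F].
\]

\begin{lemma}\label{green}
Let $F$ be supported in $\Omega_R$. Then $\Box\cG F=F$, and $\cG F$ is supported in $\Omega_R$. The following bounds hold.
\begin{enumerate}[label=\rm(\alph*)]
\item $\|\cG F\|_\cZ\lesssim\|F\|_\cY$.
\item $\|\cG F\|_\cZ\lesssim W^\eta\|F\|_{L^1L^2}$ if each $F(t)$ is supported in a shell $r(t)\le|x|\le r(t)+W$, where $W\ge1$.
\item $\|\jp s\rho_F\|_{H^\sigma}\lesssim\|\jp x^{3/2}F\|_{L^1L^2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
In the cone $t+|x|<-R$, both terms of $\cG F$ vanish. In the cone $t-|x|>R$, the advanced solution vanishes, so $\cR F=\PP\rho_F=\PP[\chi\rho_F]$. This proves the support property.

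We claim that
\begin{equation}\label{Gbound}
 \|\cG F\|_\cZ\lesssim\|F\|_{L^1L^2}+\|F\|_{L^1\dot H^{-\eta}}.
\end{equation}
By \eqref{profile}, the right side controls $\rho_F$ in $\dot H^\sigma\cap\dot H^{\sigma-\eta}$. We must bound $\chi\rho_F$ in $\dot H^\sigma$, which is immediate for $\sigma=0$. For $\sigma=\frac12$, we have $\int|\chi(s)-\chi(s')|^2|s-s'|^{-2}ds'\lesssim\jp s^{-1}$. The difference formula for the norm and Hardy's inequality give
\[
 \|\chi\rho\|_{\dot H^{1/2}}\lesssim\|\rho\|_{\dot H^{1/2}}+\|\jp s^{-1/2}\rho\|_2
 \lesssim\|\rho\|_{\dot H^{1/2}}+\|\rho\|_{\dot H^{1/2-\eta}}.
\]
This proves \eqref{Gbound}. Part (a) follows from the dual Hardy inequality
\begin{equation}\label{hardy}
 \|g\|_{\dot H^{-\beta}}\lesssim\||x|^\beta g\|_2,\qquad 0\le\beta<N/2.
\end{equation}

By \eqref{trace}, a function $\varphi$ of frequency $2^j$ has $L^2$ norm at most $C\min(1,2^jW)^{1/2}\|\varphi\|_2$ on a shell of width $W$. Summing in $j$, we bound the norm of any $\varphi$ on the shell by $CW^\eta\|\varphi\|_{\dot H^\eta}$. Duality and \eqref{Gbound} give (b).

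For (c), we differentiate \eqref{profile} in $\omega$. By Minkowski and Plancherel, $\|\jp s\rho_F\|_{H^\sigma}$ is bounded by a constant times
\[
 \sum_{\beta\in\{0,\sigma\}}\int\Big(\jp t\|F(t)\|_{\dot H^{-\beta}}+\|xF(t)\|_{\dot H^{-\beta}}+\|F(t)\|_{\dot H^{-1-\beta}}\Big)dt.
\]
We apply \eqref{hardy}, using $1+\sigma<N/2$ and $\jp t\lesssim\jp x$ on $\Omega$.
\end{proof}

\subsection{Sums of packets}
\begin{lemma}\label{square}
Let $v_j$ be finitely many packets. Suppose $\lambda_j\asymp\lambda$ and $|a_i-a_j|\ge\lambda$ for $i\ne j$. Then
\[
 \Big\|\sum_j\lambda_j^{1-\frac N2}v_j\Big(\frac{t-a_j}{\lambda_j},\frac x{\lambda_j}\Big)\Big\|_\cX^2\lesssim\sum_j\|v_j\|_\cP^2 .
\]
\end{lemma}
\begin{proof}
By scaling, $\lambda=1$. The sum has the form $\cR F+\PP\sum_j\rho_j$, where
\[
 \|\jp xF(t)\|_2\lesssim\sum_j\jp{t-a_j}^{-2}\|v_j\|_\cP,\qquad
 \|\jp{s-a_j}\rho_j\|_{H^\sigma}\lesssim\|v_j\|_\cP .
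\]
Plancherel and \eqref{trace} in the Fourier variable give $\|\int e^{\pm is|D|}F(s)\,ds\|_2\lesssim\|\jp xF\|_{L^2_{t,x}}$. Since $p>2$, the Strichartz estimate and the Christ--Kiselev lemma \cite{CK} give $\|\cR F\|_\cX\lesssim\|\jp xF\|_{L^2_{t,x}}$. Schur's test bounds the last norm as required.

The map $(\psi_j)\mapsto\sum_j\jp{s-a_j}^{-1}\psi_j$ is bounded from $\ell^2H^k$ to $H^k$ for $k=0,1$, by Cauchy--Schwarz. Interpolation gives the bound for $\sum_j\rho_j$ in $H^\sigma$.
\end{proof}

\subsection{The range of the linearized operator}
Let $Q\in\Sigma$ and $V=f'(Q)$. We use two known results.
\begin{itemize}[leftmargin=*]
\item If $\omega>0$, $L_QY=\omega^2Y$ and $\jp x^{-1/4}Y\in L^2$, then $Y=0$. This is Kato's theorem \cite{Kato}.
\item If $\kappa>0$, $L_QY=-\kappa^2Y$ and $0\ne Y\in L^2$, then $r^{(N-1)/2}e^{\kappa r}Y(r\,\cdot)$ has a nonzero limit in $L^2(\Sp^{N-1})$ as $r\to\infty$. This is Meshkov's theorem, in the form of \cite[Proposition~3.9]{DKM16}.
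\end{itemize}
We set $\cW_R=\{w\in\cZ_R:\Box w\in\cY_R\}$.

\begin{proposition}\label{range}
The operator $I-V\cG$ is Fredholm on $\cY$. The subspace $(\Box-V)\cW_1$ of $\cY$ is closed, and its annihilator $\cN$ is finite-dimensional. Every $\zeta\in\cN$ has the form
\begin{equation}\label{zeta}
 \zeta=K_0+tK_1,\qquad K_0,K_1\in\ker L_Q,\qquad \ord K_0\ge l,\quad\ord K_1>l .
\end{equation}
In particular, $|f''(Q)\zeta|\lesssim\jp x^{-4}$ on $\Omega$.
\end{proposition}
\begin{proof}
By \eqref{holder} and Rellich's theorem, multiplication by $V$ is compact from $\cZ_R$ to $\cY_R$. Hence $(\Box-V)\cG=I-V\cG$ is Fredholm on $\cY_R$, and $(\Box-V)\cW_R$ is closed and of finite codimension. Let $\cN_R$ be its annihilator. Each $\zeta\in\cN_R$ satisfies
\begin{equation}\label{dual}
 \one_{\Omega_R}\jp x^{-1/4}\zeta\in L^\infty L^2
\end{equation}
and solves $(\Box-V)\zeta=0$ in the interior of $\Omega_R$.

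By finite propagation, $\zeta$ is the restriction of the global solution with the same data in $L^2_{\rm loc}\times H^{-1}_{\rm loc}$ at $t=0$. We identify the two. The spaces $\cN_R$ then decrease with $R$. Being finite-dimensional, they are constant on some interval $[R_1,R_2]\subset[\frac12,1]$ with $R_1<R_2$. Time translations of size at most $R_2-R_1$ map $\cW_{R_1}$ into $\cW_{R_2}$, and hence $\cN_{R_2}$ into $\cN_{R_1}$. Thus $\cN_{R_1}\supset\cN$ is invariant under all time translations, and $\partial_t$ acts on it.

Let $e^{\mu t}Y(x)\ne0$ be an eigenvector in the complexification, so that $L_QY=-\mu^2Y$ and $\jp x^{-1/4}Y\in L^2$. Kato's theorem excludes $\mu\in i\R\setminus\{0\}$. If $\re\mu\ne0$, then \eqref{dual} implies $Y\in L^2$. By self-adjointness, $\mu=\pm\kappa$ with $\kappa>0$.

In that case, take any spherical harmonic $b$ and $0\le\psi\in C_c^\infty(-R_1,R_1)$ with $\psi\ne0$. The free wave $w=\PP[\psi b]$ belongs to $\cW_{R_1}$, so $\iint e^{\mu t}YVw=0$. Moreover,
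\[
 \int e^{\mu t}w\,dt=c\int e^{-\mu\theta\cdot x}b(\theta)\,d\theta=c'I(r)b(x/r),\qquad c'\ne0,
\]
where $r=|x|$ and $I(r)\sim r^{-(N-1)/2}e^{\kappa r}$ is a power of $r$ times a modified Bessel function. Let $y(r)=\int Y(r\theta)b(\theta)\,d\theta$. Since $VY=(\kappa^2-\Delta)Y$, Green's formula gives $r^{N-1}(yI'-y'I)\to0$. Hence $(y/I)'=o(e^{-2\kappa r})$, and integration from infinity gives $y=o(r^{-(N-1)/2}e^{-\kappa r})$. As $b$ is arbitrary, this contradicts Meshkov's theorem.

Thus $\partial_t$ is nilpotent, and each nonzero $\zeta$ is a polynomial $\sum_{j\le d}t^jK_j$ with $\jp x^{-1/4}K_j\in L^2$ and $K_d\ne0$. We have $L_QK_d=0$. Interior elliptic estimates give $|K_d|\lesssim\jp x^{1/4-N/2}$. Then $K_d=(-\Delta)^{-1}(VK_d)$ is $O(\jp x^{2-N})$ and belongs to $\dot H^1$. If $d\ge2$, then $L_QK_{d-2}=-d(d-1)K_d$. With a cutoff $\varphi_r$ to $|x|\lesssim r$, this would give
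\[
 d(d-1)\int\varphi_rK_d^2=-\int K_{d-2}L_Q(\varphi_rK_d)=O(r^{1/4-N/2}),
\]
which is impossible as $r\to\infty$. Hence $d\le1$, and $K_0,K_1\in\ker L_Q$.

For $N=3$, the condition $\jp x^{-1/4}K_0\in L^2$ excludes $\ord K_0=0$. Finally, if $\ord K_1=n\le l$, then
\[
 \|t\jp x^{-1/4}K_1\|_{L^2(|x|>|t|)}\asymp|t|^{\frac{11}4-\frac N2-n}\longrightarrow\infty,
\]
contrary to \eqref{dual}.
\end{proof}

\section{Radiation packets and control on one cone}\label{sec:control}

We prove Proposition~\ref{control}. Let $Q$ be admissible, and let $q$ satisfy \eqref{qclass}. In this section, $o(1)$ denotes a quantity that tends to zero as $\Lambda\to\infty$, uniformly in $q$. The bounds \eqref{holder} hold with constant $o(1)$ when the two weights are replaced by $f'(q)-V$ and $f''(q)-f''(Q)$.

\subsection{A right inverse modulo the zero modes}
Let $\pi:\cY\to\cN^*$ be the pairing, and let $\iota$ be a right inverse of $\pi$. By Proposition~\ref{range}, $\ker\pi=(\Box-V)\cW_1$. We choose a bounded $B_1$ on $\cY$ such that $I-(I-V\cG)B_1$ has finite rank. Then $I-(I-V\cG)B_1-\iota\pi$ has finite rank and takes values in $\ker\pi$. So it equals $(\Box-V)B_2$ for a bounded finite-rank map $B_2:\cY\to\cW_1$. We set
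\[
 B=\cG B_1+B_2,\qquad U_q=\big(I-(f'(q)-V)B\big)^{-1}=I+o(1).
\]
Since $(\Box-V)B=I-\iota\pi$, we have
\begin{equation}\label{inverse}
 (\Box-f'(q))BU_q=I-\iota\pi U_q .
\end{equation}

\subsection{Positive spanning}
A \emph{beam} consists of $\theta_0\in\Sp^{N-1}$, a real $\psi\in C_c^\infty(-1,1)$ and a complex $\alpha\in C_c^\infty(\theta_0^\perp)$. We write $x_\perp$ for the projection of $x$ onto $\theta_0^\perp$, and $\check\alpha(y)=\int e^{i\xi\cdot y}\alpha(\xi)\,d\xi$. The impulse of the beam is the element of $\cN^*$ given by
\[
 \mathsf j(\zeta)=\frac14\iint f''(Q)\,\zeta\,\psi(t+\theta_0\cdot x)^2|\check\alpha(x_\perp)|^2\,dx\,dt .
\]

\begin{lemma}\label{span}
The impulses and the vectors $\pi(Vh_b)$, $b\in\cB$, generate $\cN^*$ as a convex cone.
\end{lemma}
\begin{proof}
Otherwise there is a nonzero $\zeta=K_0+tK_1\in\cN$ with $\mathsf j(\zeta)\ge0$ for all beams and $\iint\zeta Vh_b=0$ for all $b$. The wave $h_b$ is even in $t$, and $\int h_b\,dt=c\,b(x)$ with $c>0$. Hence $\int(-\Delta K_0)b\,dx=0$. If $\ord K_0=l$, Green's formula and \eqref{tail} evaluate this integral as $(N-2+2l)\int_{\Sp^{N-1}}Hb$, which is nonzero for $b=H$. By \eqref{zeta}, both $K_0$ and $K_1$ therefore have order greater than $l$.

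We let $\psi^2$ and $|\check\alpha|^2$ concentrate at $s\in(-1,1)$ and $y\in\theta_0^\perp$. In the limit,
\[
 \int_\R\big[f''(Q)\big(K_0+(s-r)K_1\big)\big](y+r\theta_0)\,dr\ge0 .
\]
Adding the same inequality for $-\theta_0$ cancels the term $rK_1$. Thus $f''(Q)(K_0+sK_1)$ has nonnegative line integrals. Admissibility gives $K_0+sK_1=0$ for all $|s|<1$, so $\zeta=0$.
\end{proof}

Finitely many impulses $\mathsf j_1,\dots,\mathsf j_m$ suffice in Lemma~\ref{span}. We set
\[
 \Psi_0(c,b)=\sum_ic_i^2\mathsf j_i+\pi(Vh_b),\qquad c\in\R^m,\quad b\in\cB .
\]
Writing $-\sum_i\mathsf j_i$ as an element of the cone, we find a zero of $\Psi_0$ with all $c_i\ge1$. The differential of $\Psi_0$ there is onto. By the inverse function theorem with parameters, there is $\eps_0>0$ with the following property. Every polynomial map of degree at most two, with coefficients within $\eps_0$ of those of $\Psi_0$, has a right inverse on the ball of radius $\eps_0$ in $\cN^*$. The size and Lipschitz constant of this right inverse are bounded uniformly.

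\subsection{Exact packets}
For a beam and a large frequency $\omega$, we put
\[
 e_\omega=-\re\int_{\theta\cdot\theta_0>0}\omega^{-2}\big[\partial_s^2(e^{i\omega s}\psi)\big](t+\theta\cdot x)\,\omega^{N-1}\alpha(\omega\theta_\perp)\,d\theta .
\]
This is a free wave whose profile is smooth and supported in $|s|<1$. In particular, it is supported in $\Omega$. By Plancherel,
\[
 \sup_t\|e_\omega(t)\|_2\lesssim\omega^{-2}\|e^{i\omega s}\psi\|_{\dot H^{(5-N)/2}}\,\omega^{\frac{N-1}2}\lesssim1 .
\]
Thus $\jp x^{-2}e_\omega$ in $L^2_{t,x}$ and $Ve_\omega$ in $\cY$ are bounded and have uniformly small tails. The substitution $\theta_\perp=\xi/\omega$ shows that, locally uniformly as $\omega\to\infty$,
\begin{equation}\label{wkb}
 e_\omega-\re\big[e^{i\omega(t+\theta_0\cdot x)}\psi(t+\theta_0\cdot x)\check\alpha(x_\perp)\big]\longrightarrow0 .
\end{equation}
Hence $Ve_\omega\rightharpoonup0$ in $\cY$. By Hardy's inequality and Rellich's theorem, multiplication by $\jp x^{-2}$ is compact from $\cZ_1$ to $L^2_{t,x}$. It follows that $\jp x^{-2}B(Ve_\omega)\to0$ in $L^2_{t,x}$.

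Let $d$ exceed the rank of $(\pi,B_2)$. For each $i\le m$, we take $d$ waves $e_{i1},\dots,e_{id}$ built from the $i$th beam. The $md$ frequencies are $\omega,2\omega,\dots,md\omega$. We put $\widehat e_{ij}=e_{ij}+B(Ve_{ij})$. By \eqref{wkb}, the Riemann--Lebesgue lemma and the last assertion of Proposition~\ref{range},
\begin{equation}\label{gram}
 \pi\big(\tfrac12f''(Q)\widehat e_{ij}\widehat e_{i'j'}\big)\longrightarrow\delta_{ii'}\delta_{jj'}\,\mathsf j_i\qquad(\omega\to\infty).
\end{equation}
We fix $\omega$ so that the errors in \eqref{gram} are much smaller than $\eps_0/d$. This choice does not depend on $q$ or $\Lambda$.

For each $q$ and $i$, the choice of $d$ gives a unit vector $\xi^i\in\R^d$ such that $e_i=\sum_j\xi^i_je_{ij}$ satisfies $(\pi,B_2)U_q(f'(q)e_i)=0$. We define
\[
 v_i=e_i+BU_q(f'(q)e_i)=\sum_j\xi^i_j\widehat e_{ij}+o_\cZ(1).
\]
By \eqref{inverse}, $\Box v_i=f'(q)v_i$. Since the $B_2$ term vanishes, $v_i=e_i+\cG\Box v_i$. The support condition and Hardy's inequality give
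\[
 \|\jp x^\beta\Box v_i(t)\|_2\lesssim\jp t^{\beta-3},\qquad 0\le\beta\le3 .
\]
Taking $\beta=1$, and then $\beta=\frac32$ in Lemma~\ref{green}(c), we obtain $\|v_i\|_\cP\lesssim1$ uniformly in $q$.

\subsection{Choice of the amplitudes}
With $v=\sum_ic_iv_i$, we set
\[
 \Psi(c,b)=\pi U_q\big(\tfrac12f''(q)v^2+f'(q)h_b\big).
\]
By \eqref{gram} and $|\xi^i|=1$, the coefficients of $\Psi$ are within $\eps_0$ of those of $\Psi_0$ when $\Lambda$ is large. For $\|F\|_\cY\le\Lambda^{-1}$, we use the right inverse to solve $\Psi(c,b)=-\pi U_qF$, and put
\[
 w=BU_q\big(\tfrac12f''(q)v^2+f'(q)h_b+F\big).
\]
Then \eqref{inverse} and $\Box h_b=0$ give \eqref{onecone}. The size and Lipschitz constant of $F\mapsto(v,b,w)$ are bounded independently of $q$ and of large $\Lambda$. This proves Proposition~\ref{control}.

\section{The nonlinear construction along a prescribed curve}\label{sec:glue}

We prove Proposition~\ref{glue}. Let $s(t)=|\log_2|t||$, for $t\ge1$ if $\nu<1$ and for $-1\le t<0$ if $\nu>1$. We define $t_n$ by $s(t_n)=n$, and set
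\begin{gather*}
 I_n=[t_n,t_{n+1}),\qquad\lambda_n=\lambda(t_n),\qquad T_n=|t_n|/\lambda_n=2^{|1-\nu|n},\\
 \delta_n^2=T_n^{-39/20},\qquad\Lambda_n=\log(n+1).
\end{gather*}
We take $n\ge n_0$ with $n_0$ large, and first solve the equation in
\[
 \Gamma=\{t-|x|\ge t_{n_0},\ t<T_+\}.
\]
Constants may depend on $\nu$ and $\gamma$, but not on $n$ or $n_0$. We write $C_n$ for any quantity bounded by $e^{C\sqrt n}$. It grows more slowly than every positive power of $T_n$.

\subsection{The approximate core}
Let $q^0(t)=\gamma(s(t))_{\lambda(t)}$. Fix a smooth radial cutoff $\chi_0$, equal to one for $|x|\le\frac18$ and supported in $|x|\le\frac14$. We set $q=\chi_0(x/|t|)q^0$, and $q=0$ at times where $s(t)$ is undefined. The bounds on $\gamma,\gamma',\gamma''$ give
\begin{equation}\label{symbol}
 |\partial_t^j\partial_x^\beta q^0|\lesssim|t|^{-j}\lambda^{1-\frac N2-|\beta|}\jp{x/\lambda}^{2-N-|\beta|},\qquad j+|\beta|\le2 .
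\end{equation}
In particular,
\begin{equation}\label{corelimit}
 \|\vec q(t)-(q^0(t),0)\|_\cH\longrightarrow0\qquad(t\to T_+).
\end{equation}

For $N=4,5$ we put $k=k_n=0$. For $N=3$ we add the wave emitted by the monopole $m(t)=\lim_{|x|\to\infty}|x|q^0(t,x)$. We have $|m^{(j)}|\lesssim\lambda^{1/2}|t|^{-j}$ for $j\le2$. For $|x|\ge\lambda$, the function $q^0-m/|x|$ satisfies \eqref{symbol} with an extra factor $\lambda/|x|$. Take $\varphi\in C_c^\infty(-1,1)$ whose integer translates sum to one, and let $m_n=\varphi(s(t)-n)m$, extended by zero. With $r=|x|$, we set
\[
 k_n=\frac{m_n(t+r)+m_n(t-r)-2\chi_0(x/|t|)m_n(t)}{2r},\qquad k=\sum_{n\ge n_0}k_n .
\]
The function $k_n$ vanishes for $t-r\ge t_{n+1}$. By scaling and Taylor's formula,
\begin{equation}\label{kbound}
 \|k_n\|_\cZ\lesssim T_n^{-1/2},\qquad |k|\lesssim\lambda^{1/2}r/t^2\quad\text{on }\Gamma\cap\{r\le|t|/2\}.
\end{equation}
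In $\Gamma\cap\{r>0\}$ we have $\Box(q+k)=\Box\big(\chi_0(x/|t|)(q^0-m/r)\big)$.

In all three dimensions, the error $E=f(q)-\Box(q+k)+f'(q)k$ is supported in $|x|\le|t|/4$. Let $y=x/\lambda$. On $\Gamma$, for $t\in I_n$, the preceding bounds show that $\lambda^{1+N/2}|E|$ is $O(T_n^{-2}|y|^{2-N-l})$ for $|y|\ge1$ and $O(T_n^{-2}|y|^{-l})$ for $|y|\le1$. Hence
\begin{equation}\label{Ebound}
 \|\one_\Gamma E(t)\|_2\le C_n\lambda_n^{-1}T_n^{-2},\qquad t\in I_n .
\end{equation}
We write $\cL=\Box-f'(q)$.

\subsection{Vertices and the distribution of sources}
We bisect $I_n$ repeatedly, down to \emph{cells} of length $M_n\lambda_n$ with $\sqrt n\le M_n<2\sqrt n$. All intervals are closed on the left and open on the right. The left endpoints of the cells are the \emph{vertices}. For a vertex $a\in I_n$, we put $\delta_a=\delta_n$, $\Lambda_a=\Lambda_n$ and
\begin{gather*}
 \cS_aw=\lambda(a)^{1-\frac N2}w\Big(\frac{t-a}{\lambda(a)},\frac x{\lambda(a)}\Big),\qquad \cS_a'=\lambda(a)^{-2}\cS_a,\\
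 \Omega^a=\{|t-a|\le|x|+\lambda(a)\}.
\end{gather*}
The map $\cS_a$ preserves the norms of $\cX$ and $\cZ$, and $\cS_a'$ preserves that of $L^1L^2$.

On $\Omega^a\cap\supp q$ we have $\frac12\le t/a\le2$. By \eqref{symbol}, the function $q_a=\cS_a^{-1}q$ satisfies
\[
 |q_a|\le A\jp x^{2-N},\qquad|q_a-\gamma(s(a))|\lesssim T_n^{-1}\qquad\text{on }\Omega .
\]
Thus \eqref{onecone} can be solved for $q_a$, with constant $\Lambda_a$.

We now partition $\Gamma$. Let $J\subset I_n$ be an interval of the bisection with $M_n\lambda_n\le|J|\le|I_n|/16$. We call $J$ \emph{maximal} if $|J|=|I_n|/16$. We set $R_J=|J|/\lambda_n$ and
\[
 \cA_J=\{(t,x)\in\Gamma:\ t-|x|\in J,\ |J|\le|x|<2|J|\},
\]
omitting the upper bound on $|x|$ when $J$ is maximal. The rest of $\Gamma$ consists of the sets $\{t-|x|\in J,\ |x|<|J|\}$, where $J$ is a cell. Let $\cD_J$ be the part of such a set whose points lie in at most one $\Omega^a$. We add its other points to $\cA_J$. For intervals that are not cells, we put $\cD_J=\emptyset$.

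An added point lies in two of the sets $\Omega^a$, so $|x|\gtrsim|J|$. Neither vertex precedes $\inf J$, so one of them is at least $\sup J$. The point therefore lies in $\Omega^{\sup J}$.

We put $\cV_J=\{\sup J\}$ if $J$ is a cell. Otherwise $\cV_J$ is the set of vertices in $[\sup J,\sup J+|J|]$. In all cases,
\begin{equation}\label{whitney}
 \#\cV_J\asymp R_J/M_n,\qquad\cA_J\subset\Omega^a\quad(a\in\cV_J),\qquad|x|\gtrsim|J|\quad\text{on }\cA_J .
\end{equation}
A vertex $a\in I_n$ belongs to $\cV_J$ for at most two intervals $J$ of each length, and these lie in $I_{n-1}\cup I_n$. We write $\cD^a=\cD_J$ for the cell $J$ ending at $a$, if there is one. In the coordinates of $\cS_a$, the set $\cD^a$ lies in $\{|t|,|x|\le C_0M_n\}$ for a fixed $C_0$.

\begin{lemma}\label{distribute}
There is a linear map that assigns to $\cE\in L^1L^2(\Gamma)$ pairs $(F_a,g_a)\in\cY\times\cZ_{C_0M_n}$, for the vertices $a\in I_n$, $n\ge n_0$, such that
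\begin{gather}
 \one_\Gamma\cE=\sum_a\delta_a^2\big(\cS_a'F_a+\cL\cS_ag_a\big),\label{split}\\
 \delta_a^2\big(\|F_a\|_\cY+\|g_a\|_\cZ\big)\lesssim C_n\|\cE\|_{L^1L^2(\cD^a)}+\sum_{J:\,a\in\cV_J}M_nR_J^{\eta-1}\|\cE\|_{L^1L^2(\cA_J)}.\label{splitbound}
\end{gather}
\end{lemma}
\begin{proof}
We divide $\one_{\cA_J}\cE$ equally among the vertices of $\cV_J$. Write the share of $a$ as $\cS_a'F$. By \eqref{whitney}, $F$ is supported in $\Omega$. Its time slices lie in shells of width $O(R_J)$. With $g=\cG F$, we have $F=f'(q_a)g+(\Box-f'(q_a))g$. By Lemma~\ref{green}(b) and \eqref{holder}, the pair $(f'(q_a)g,g)$ has norm $O(R_J^\eta\|F\|_{L^1L^2})$.

Next write $\one_{\cD^a}\cE=\cS_a'F$. Let $w_\pm$ solve $(\Box-f'(q_a))w_\pm=\one_{\pm t>0}F$ and vanish for $\pm t\ge C_0M_n$. Choose smooth $\chi_\pm(t)$, equal to one for $\pm t\ge0$ and to zero for $\pm t\le-1$. We set $g=\chi_+w_++\chi_-w_-$. Then
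\[
 F-(\Box-f'(q_a))g=-\sum_\pm(2\chi_\pm'\partial_tw_\pm+\chi_\pm''w_\pm)
\]
is supported in $\{|t|\le1,\ |x|\lesssim M_n\}\subset\Omega$. By Gronwall's inequality in $H^1\times L^2$, its $\cY$ norm and $\|g\|_\cZ$ are at most $e^{CM_n}\|F\|_{L^1L^2}$. At each vertex we add these pairs and divide by $\delta_a^2$.
\end{proof}

\subsection{The ansatz}
The unknown is a sequence $X=(F_a,g_a)_a$, in the spaces of Lemma~\ref{distribute}, with
\[
 \|X\|=\sup_a\Lambda_a\big(\|F_a\|_\cY+\|g_a\|_\cZ\big)\le1 .
\]
Let $(v_a,b_a,w_a)$ solve \eqref{onecone} for $q_a$ and $F_a$. To obtain finite energy from $h_{b_a}$, we subtract a copy centered at time $-a$. Thus we set
\begin{gather*}
 h^a(t,x)=(\cS_ah_{b_a})(t,x)-(\cS_ah_{b_a})(t+2a,x),\qquad v^a=\delta_a\cS_av_a,\\
 z_a=v^a+\delta_a^2\big(h^a+\cS_a(w_a+g_a)\big),\qquad z^{(n)}=k_n+\sum_{a\in I_n}z_a,\qquad z=\sum_{n\ge n_0}z^{(n)} .
\end{gather*}
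For $a\in I_n$, the rescaled profile of $h^a$ is $b_a(\theta)\big(\Phi(s)-\Phi(s+2a/\lambda(a))\big)$. Hence $\|h^a\|_\cZ\lesssim T_n^{1/2}|b_a|$.

When $t$ has the sign of $a$, the subtracted copy is supported in $|x|\ge|t|+|a|-\lambda(a)$. So it vanishes for $|x|\le|t|$, and also for $t-|x|>a+\lambda(a)$. In particular it misses $\supp q$, and
\begin{equation}\label{Lz}
 \cL z_a=\tfrac12f''(q)(v^a)^2+\delta_a^2\big(\cS_a'F_a+\cL\cS_ag_a\big).
\end{equation}
There are $O(T_n/M_n)$ vertices in $I_n$. We use Lemma~\ref{square} for the packets and the triangle inequality for the other terms. With \eqref{kbound}, this gives
\begin{equation}\label{block}
 \Big\|\sum_{a\in I_n}v^a\Big\|_\cX\lesssim\Lambda_n\Big(\frac{T_n}{M_n}\Big)^{1/2}\delta_n,\qquad
 \Big\|z^{(n)}-\sum_{a\in I_n}v^a\Big\|_\cX\lesssim\Lambda_nT_n^{3/2}\delta_n^2 .
\end{equation}
Both bounds decay geometrically in $n$. The series for $z$ thus converges in $\cX$, and $\|z\|_\cX\to0$ as $n_0\to\infty$.

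Let $N_q(z)=f(q+z)-f(q)-f'(q)z$, and set
\[
 \cE=E+N_q(z)-\tfrac12f''(q)\sum_a(v^a)^2 .
\]
By \eqref{Lz}, for $t_{n_0}<t<T_+$ we have
\begin{equation}\label{residual}
 \Box(q+z)-f(q+z)=\sum_a\delta_a^2\big(\cS_a'F_a+\cL\cS_ag_a\big)-\cE .
\end{equation}
We denote by $\Theta(X)$ the sequence that Lemma~\ref{distribute} assigns to $\cE$.

\subsection{The contraction}
\begin{lemma}\label{contraction}
For large $n_0$, the map $\Theta$ is a contraction of the ball $\|X\|\le1$.
\end{lemma}
\begin{proof}
We fix $J\subset I_n$, drop the index $n$ from $M,T,\delta,\Lambda$, and write $R=R_J\in[M,T]$. Let $v=\sum_av^a$. With all norms taken on $\cA_J\cup\cD_J$, we claim that
\begin{equation}\label{local}
 \|v\|_S^2+\sum_a\|v^a\|_S^2\lesssim\Lambda^2\frac RM\delta^2,\qquad\|z-v\|_S\le C_nR^{3/2}\delta^2 .
\end{equation}
If $J$ is maximal, then $R\asymp T$, and only the terms $z^{(n')}$ with $n'\ge n-1$ contribute. We sum \eqref{block} and the bounds $\|v^a\|_S^2\le\Lambda_a^2\delta_a^2$.

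If $J$ is not maximal, then $|x|\le|t|/2$ on the set. The subtracted copies vanish there, and only $O(R/M)$ vertices contribute. These lie in $I_{n-1}\cup I_n\cup I_{n+1}$ and satisfy $|t-a|+|x|\lesssim|J|$. We use Lemma~\ref{square} for $v$, the bound \eqref{hlocal} for each $h^a$, and the $\cZ$ bounds for $w_a$ and $g_a$. The pointwise bound in \eqref{kbound} gives $\|k\|_S\lesssim R^{3/2}T^{-2}$. This proves \eqref{local}.

On $\cA_J$ we use $|N_q(z)|\lesssim|q|^{p-2}z^2+|z|^p$. By \eqref{symbol} and \eqref{whitney},
\[
 \|q\|_{S(\cA_J)}^{p-2}\lesssim R^{-(p-2)(N-2)/2}\le R^{-1/2}.
\]
The numbers $R^{1/2}\delta$ and $R^{3/2}\delta^2$ are at most one, and $p\ge\frac73$. By H\"older, \eqref{Ebound} and \eqref{local},
\[
 \|\cE\|_{L^1L^2(\cA_J)}\lesssim\Lambda^2\frac{R^{1/2}}M\delta^2+C_n\Big(RT^{-2}+R^{5/2}\delta^4+(R^{1/2}\delta)^{7/3}+(R^{3/2}\delta^2)^{7/3}\Big).
\]
After division by $R\delta^2$, the four terms in the bracket are at most $T^{-1/20}$, $T^{-9/20}$, $T^{-19/120}$ and $T^{-1/10}$. Since $\eta=\frac1{100}$, we obtain
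\begin{equation}\label{far}
 \delta^{-2}MR^{\eta-1}\|\cE\|_{L^1L^2(\cA_J)}\lesssim\Lambda^2R^{-1/4}+C_nT^{-1/25}.
\end{equation}

On $\cD_J$ at most one packet is nonzero at each point, so $\sum_a(v^a)^2=v^2$. Here $R=M$ and $\|q\|_{S(\cD_J)}\le C_n$. Taylor's formula gives
\[
 |N_q(z)-\tfrac12f''(q)v^2|\lesssim|z|^{7/3}(|q|+|z|)^{p-7/3}+|q|^{p-2}|z-v|\,|z+v| .
\]
By \eqref{Ebound} and \eqref{local}, we have
\begin{equation}\label{near}
 \delta^{-2}\|\cE\|_{L^1L^2(\cD_J)}\le C_n(T^{-1/20}+\delta^{1/3}).
\end{equation}

Since $\sum_a\delta_a^2<\infty$, these bounds imply $\cE\in L^1L^2(\Gamma)$. We insert \eqref{far} and \eqref{near} in \eqref{splitbound}, and sum over the $O(n)$ dyadic values of $R\gtrsim M$. The result is
\begin{equation}\label{small}
 \|\Theta(X)\|\lesssim\sup_{n\ge n_0}\big(\Lambda_n^3M_n^{-1/4}+C_nT_n^{-1/25}\big).
\end{equation}
The right side tends to zero as $n_0\to\infty$.

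For two unknowns $X,\widetilde X$, the terms $E$ and $k$ are the same. The differences of $v_a,b_a,w_a,g_a$ have norm at most $\|X-\widetilde X\|$, by the Lipschitz bound in the definition of controllability. Hence the differences of $v^a$, $v$ and $z-v$, divided by $\|X-\widetilde X\|$, satisfy \eqref{local}. We also have
\begin{gather*}
 |\partial_zN_q(z)|\lesssim|q|^{p-2}|z|+|z|^{p-1},\\
 |\partial_zN_q(z)-f''(q)z|\lesssim|z|^{4/3}(|q|+|z|)^{p-7/3}.
\end{gather*}
The same H\"older estimates, with one factor replaced by a difference, bound the Lipschitz constant of $\Theta$ by the right side of \eqref{small}.
\end{proof}

\subsection{The solution and its radiation}
Let $X$ be the fixed point of $\Theta$, and let $t_*=t_{n_0+1}$. For $t_*\le t<T_+$, the set $\{|x|\le|t|/4\}$ lies in $\Gamma$. Thus $q=E=0$ outside $\Gamma$, and \eqref{split} and \eqref{residual} give
\[
 \Box(q+z)=f(q+z)-\one_{\Gamma^c}f(z).
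\]
Since $\|z\|_S$ is small, a contraction in $S([t_*,T_+)\times\R^N)$ solves
\[
 g(t)=-\int_t^{T_+}S_0(t-s)\big[\one_{\Gamma^c}f(z+g)\big](s)\,ds .
\]
The energy and $S$ norms of $g$, and $\|\Box g\|_{L^1L^2}$, are $O(\|z\|_S^p)$. By finite propagation, $g=0$ in $\Gamma$. Hence $u=q+z+g$ solves \eqref{nlw} on $[t_*,T_+)$.

For large $n_0$, the bound \eqref{close} follows from \eqref{corelimit} and \eqref{block}. Let $U_0$ be the free wave group. Since $\Box g$ and each $\Box z^{(n)}$ belong to $L^1L^2$, the pairs $U_0(-t)\vec g(t)$ and $U_0(-t)\vec z^{(n)}(t)$ converge in $\cH$ as $t\to T_+$. The series for $\vec z$ converges uniformly in $t$, so $U_0(-t)(\vec z+\vec g)(t)$ converges as well. We take its limit as $\vec v_L(0)$. Together with \eqref{corelimit}, this gives \eqref{decomp} and completes the proof of Proposition~\ref{glue}.

\section{Failure of fixed-profile resolution}\label{sec:obstruction}

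\begin{proof}[Proof of Corollary~\ref{every}]
The stabilizer $G_Q$ of $Q$ is compact, by the weak convergence recalled in Section~\ref{sec:curves}. The states $gQ$ and $g'Q$ have the same shape exactly when $g^{-1}\infty$ and $g'^{-1}\infty$ lie in one $G_Q$-orbit on $\Sp^N$. The zero set of $Q$ is nonempty and $G_Q$-invariant, so $G_Q$ is not transitive. An orbit with an interior point would be open and closed. Hence all orbits are nowhere dense.

By unique continuation, the zero set is also nowhere dense. We can therefore choose a small closed ball $\mathcal U\subset G$, as near the identity as we wish, such that $Q(g^{-1}\infty)\ne0$ for $g\in\mathcal U$. The set $\cC=\mathcal UQ$ is compact, connected and close to $Q$, and its elements have nonzero monopole. By Baire's theorem, it meets uncountably many shapes. We apply Theorem~\ref{main} to $\cC$ and increase $t_*$ if necessary.

Suppose there were a free wave $\widetilde v$ and a countable set $\mathcal F\subset\cH$ such that every sequence $\tau_n\to T_+$ has a subsequence with
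\[
 \vec u(\tau_n)=\vec{\widetilde v}(\tau_n)+\sum_{j=1}^J\cT_{j,n}F_j+o_\cH(1),\qquad F_j\in\mathcal F .
\]
Here $\cT_{j,n}\in\Sim$, and the parameters are orthogonal: $\cT_{i,n}^{-1}\cT_{j,n}$ leaves every compact set for $i\ne j$.

Given $Q'\in\cC$, we choose $\tau_n$ with $Q(\tau_n)\to Q'$ and undo the dilation by $\lambda(\tau_n)$. The rescaled free waves tend weakly to zero. For $\nu<1$ this follows from dispersion, and for $\nu>1$ from $\lambda(\tau_n)\to0$. By \eqref{decomp}, the left side tends weakly to $(Q',0)$. After extraction, the parameters of at most one profile converge, and the other profiles tend weakly to zero. Thus $(Q',0)\in\Sim\cdot F_j$ for some $j$. The set $\cC$ would then meet only countably many shapes, which is a contradiction.
\end{proof}

\end{document}
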